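# Binding of hopfions and existence of the hopfion of charge 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interaction energy of hopfions in the Faddeev–Skyrme model analytically. We find the leading term of the product ansatz energy of two distant solutions in closed form. For energy minimizers we prove, with no regularity assumption, that two identical hopfions bind unless they have compact support. We also prove that a large hopfion absorbs a much smaller one of high charge, releasing almost all of its mass. It follows that the minimal energy is attained at charge 2, and on a set of charges of positive lower density. Attainment was previously known for charge ±1 and for an unspecified infinite set of charges.

## Introduction

Many nonlinear field theories have localized solutions that are protected by topology [1]. In the Faddeev–Skyrme model [2] they are classified by the Hopf invariant, and numerical minimization produces rings, links and knots [3,4]. Whether a given charge has a ground state depends on the forces between these objects, since a field may lower its energy by breaking into distant fragments.

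Ward [5] described the attractive channels of two unit hopfions by treating each as a pair of dipoles, and their collisions were simulated in [6]. Acus, Norvaišas and Shnir [7] evaluated Skyrme's product ansatz [8] numerically on approximate hopfions. They found attraction in the systems $1+1$, $1+2$ and $2+2$.

For Skyrmions, Manton, Schroers and Singer [9], following unpublished work of Castillejo and Kugler, proved attraction when the orders of the leading multipoles differ by at most two. The link with existence is discussed in [10,11]. The proof in [9] assumes Hölder continuous currents, which is not known for minimizers in either model.

The existence theory on $\mathbb R^3$ is due to Lin and Yang. They proved that the minimal energy is attained for infinitely many charges [12] and for charge $\pm1$ [13]. To our knowledge these remain the best results; see the recent account in [14]. They identify no charge above one, and give no positive density. The recent results [15,16] on minimality of the Hopf map concern unit charge on $S^3$.

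In this paper we first adapt the calculation of [9] to smooth hopfions. This gives explicit laws for the three systems of [7] (Theorem 1). The main results then concern true minimizers and assume no regularity. We determine their far field and prove attraction (Theorems 2 and 3), which gives existence at charge 2 (Theorem 4). Finally, we prove a strong binding inequality by threading flux rings through a large hopfion (Theorem 5), which gives existence for a positive proportion of all charges (Theorem 6).

## The model

The static energy of a field $u:\mathbb R^3\to S^2$ is

$$E(u)=\int\mathcal E(u),\qquad \mathcal E(u)=|\nabla u|^2+\tfrac12|B|^2,\qquad F_{ij}=u\cdot(\partial_iu\times\partial_ju)=\epsilon_{ijk}B_k .$$

This is $32\pi^2$ times the energy used in [7]. We admit all $u\in W^{1,2}_{\rm loc}$ of finite energy, normalized by $u-\mathbf e\in L^6$ with $\mathbf e=(0,0,1)$. We put $z=u_1+iu_2$ and identify $\mathbb C$ with $\mathbf e^\perp$. The area form of $S^2$ is $\omega$. The notation $X\lesssim Y$ means $X\le CY$.

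The Hopf charge is

$$Q(u)=\frac{H(B)}{16\pi^2},\qquad H(B)=\int W\cdot B,\qquad \operatorname{curl}W=B,\quad W\in L^2 .$$

Let $E_m=E_{-m}$ be the infimum of the energy at charge $m$. We call a minimizer of nonzero charge a *hopfion*, and write $\mathcal S$ for the set of charges of hopfions. We use three published facts [12,13,17,18].

- **(F1)** For every finite energy field, $\operatorname{div}B=0$ and $Q$ is an integer.
- **(F2)** $c|m|^{3/4}\le E_m\le C|m|^{3/4}$ with $c>0$.
- **(F3)** Every $Q\ne0$ has a *splitting* $Q=m_1+\dots+m_l$, with $m_j\in\mathcal S$ and $\sum E_{m_j}\le E_Q$.

We have $|B|\le\frac12|\nabla u|^2$, so $\int|B|^{3/2}\lesssim E$. The Hardy–Littlewood–Sobolev inequality gives

$$|H(B)-H(B')|\lesssim\|B-B'\|_{3/2}\|B+B'\|_{3/2}.\tag{1}$$

By (F1), a modification therefore preserves the charge if the old and new fields both have small energy on the set where they differ.

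Let $O(x)\in SO(3)$, with $O^{-1}\partial_iO=A_i\times$. Then

$$\partial_i(Ou)=O(\partial_iu+A_i\times u),\qquad F_{ij}(Ou)=F_{ij}+A_i\cdot\partial_ju-A_j\cdot\partial_iu+u\cdot(A_i\times A_j).\tag{2}$$

Consequently

$$\mathcal E(Ou)=\mathcal E(u)+2J_i\cdot A_i+|A\times u|^2+O(|A|^2|\nabla u|^2+|A|^4),\qquad J_i=u\times\partial_iu+\tfrac12F_{ij}\partial_ju.\tag{3}$$

The field equation is $\partial_iJ_i=0$. Hopfions satisfy it weakly, since small compactly supported rotations preserve the charge. The transverse part of $J\times\mathbf e$ has the form $\nabla z-G$, so

$$\Delta z=\operatorname{div}G,\qquad |G|\lesssim(|u-\mathbf e|+|B|)\,|\nabla u|.\tag{4}$$

For $\zeta\in\mathbb C$ let $\mathsf R(\zeta)$ be the rotation with rotation vector $\mathbf e\times\zeta$. Then $\mathsf R(\zeta)\mathbf e=\mathbf e+\zeta+O(|\zeta|^2)$.

**Cutting off a field.** Finite energy fields may be discontinuous, and the usual cutoffs do not control the quartic term. The next two lemmas overcome this. They combine projection to a skeleton [19] with averaging and retraction [20], using the fact that the image of a distant sphere has small area.

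Let $\Sigma$ be a round sphere. Write $f\prec g$ if, almost everywhere, $|df(\xi)|\le C|dg(\xi)|$ for all tangent vectors $\xi$. This bounds the $2\times2$ minors of $df$ by those of $dg$.

**Lemma 1.** *Let $\zeta\in W^{1,2}(\Sigma,\mathbb C)$ satisfy $\int|\operatorname{Jac}\zeta|\le\pi/8$. There is $\varphi\in W^{1,2}(\Sigma,S^1)$ with $\varphi\prec\zeta$ and $\varphi=\zeta/|\zeta|$ wherever $|\zeta|\ge3/4$. The constant is universal.*

*Proof.* By the area formula, the multiplicity of $\zeta$ vanishes on a set $Z\subset\{|y|<1/2\}$ of area at least $\pi/8$. The form

$$\vartheta=|Z|^{-1}\int_Z d_y\arg(y-p)\,dp$$

is uniformly continuous and universally bounded, and $d\vartheta$ has density $2\pi1_Z/|Z|$. Mollifying $\vartheta$ and using the area formula again shows that $\zeta^*\vartheta$ is closed. Hence $\zeta^*\vartheta=df$ with $f\prec\zeta$.

For $|y|>1/2$ we have $\vartheta=d(\arg y+b)$, where $b(y)$ is the mean of $\operatorname{Im}\log(1-p/y)$ over $Z$. So $c=e^{i(f-b(\zeta))}\bar\zeta/|\zeta|$ has zero gradient on $\{|\zeta|>1/2\}$.

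Take a cutoff $\chi$ equal to 0 for $|y|\le0.6$ and to 1 for $|y|\ge3/4$. For smooth $\Psi$, the function $\chi(\zeta)\Psi(c)$ has differential $\Psi(c)\,d\chi(\zeta)$. By bounded pointwise approximation this also holds for $\Psi=\operatorname{Arg}\in(-\pi,\pi]$. Now set

$$\varphi=\exp i\big(f-\chi(\zeta)(b(\zeta)+\operatorname{Arg}c)\big).\qquad\square$$

**Lemma 2.** *Let $\Sigma=\{|x|=\rho\}$ with $\rho\ge1$, and let $g\in W^{1,2}(\Sigma,S^2)$. Put*

$$\sigma=\int_\Sigma\big(|dg|^2+\tfrac12|g^*\omega|^2\big),\qquad \ell^2=\int_\Sigma|g-\mathbf e|^2 .$$

*Suppose that $\sigma+\ell^2/\rho^2\le\sigma_0$, a small universal constant. For each $0<h\le\rho$, the map $g$ has an extension to $|x|>\rho$ that equals $\mathbf e$ for $|x|\ge4\rho$ and has energy at most*

$$C\big(h\sigma+h^{-1}(\ell^2+\sigma^2)\big).\tag{5}$$

*Proof.* Put $s^2=K(\sigma+\ell^2/\rho^2)$, with $K$ a large constant. Divide $S^2$ into cells uniformly bi-Lipschitz to discs of radius $s$, with $\mathbf e$ a vertex. Let $\Gamma$ be the union of the edges.

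For each cell $D$, extend its chart onto the unit disc to a map $\kappa:S^2\to\mathbb C$ with Lipschitz constant $\lesssim1/s$. Since $\int|\operatorname{Jac}(\kappa\circ g)|\lesssim\sigma/s^2\le1/K$, Lemma 1 gives a phase $\varphi_D$. On $\{g\in D\}$ define $\tilde g=(\kappa|_D)^{-1}(\varphi_D)$.

There $|\tilde g-g|\lesssim\operatorname{dist}(g,\partial D)$, so the pieces join to a $W^{1,2}$ map $\tilde g:\Sigma\to\Gamma$. It satisfies

$$\tilde g\prec g,\qquad |\tilde g-g|\lesssim\min(s,|g-\mathbf e|),$$

with constants independent of $K$.

In the shell $\rho<|x|<\rho'=\rho+h$, interpolate linearly from $g$ to $\tilde g$ and normalize. Tangential derivatives and tangential minors are bounded by those of $g$. The radial derivative is $\lesssim|\tilde g-g|/h$, and the mixed minors are $\lesssim s|dg|/h$. The shell therefore costs $\lesssim h\sigma+h^{-1}(\ell^2+s^2\sigma)$, which is bounded by (5).

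Outside the shell, let $Y$ be the decaying harmonic extension of $\tilde g-\mathbf e$. Expansion in spherical harmonics gives

$$\int|\nabla Y|^2\lesssim\ell\sqrt\sigma+\ell^2/\rho\lesssim h\sigma+\ell^2/h .$$

At $|x|=\rho'+t\le2\rho'$, the value $Y(x)$ is $\rho'/|x|$ times a Poisson average of $\tilde g-\mathbf e$. This average is $O(\ell/t)$ by Cauchy–Schwarz. The average of $\tilde g$ lies within $C\sqrt\sigma$ of $\Gamma$, because $W^{1,2}\subset BMO$ in two dimensions.

Cut $Y$ off between radii $3\rho'/2$ and $2\rho'$, at a further cost $\lesssim\ell^2/\rho$. Then $\mathbf e+Y$ stays within $C(\sqrt\sigma+\ell/\rho)\lesssim s/\sqrt K$ of $\Gamma$. Compose it with the Lipschitz retraction onto $\Gamma$. The resulting map has rank at most one, so its quartic energy vanishes. $\square$

Let $\tau(R)$ be the energy of $u$ in $|x|>R$. The exterior trace, Hardy and Sobolev inequalities give

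$$R^{-1}\int_{|x|=R}|u-\mathbf e|^2+\int_{|x|>R}\frac{|u-\mathbf e|^2}{|x|^2}+\|u-\mathbf e\|^2_{L^6(|x|>R)}\lesssim\tau(R).\tag{6}$$

Apply Lemma 2 with $h=\rho$, on large spheres with $\rho\sigma\to0$. This makes any field constant near infinity, with the same charge and an arbitrarily small change of energy. Placing two such fields apart gives

$$E_{m+n}\le E_m+E_n .\tag{7}$$

## Analytical results

### The product ansatz

Place $u$ at the origin and $v$ at $a$, with $|a|=R$, and write $v_a=v(\cdot-a)$. Suppose that their leading multipoles are

$$f_u=P(\partial)|x|^{-1},\qquad f_v=P'(\partial)|x-a|^{-1},$$

where $P,P'$ are nonzero complex homogeneous harmonic polynomials of degrees $M,N\ge1$. By Green's formula, for any surface enclosing $0$ but not $a$,

$$V(a):=2\operatorname{Re}\oint(\bar f_v\partial_\nu f_u-f_u\partial_\nu\bar f_v)=-8\pi(-1)^N\operatorname{Re}\big[(P\bar P')(\partial_a)|a|^{-1}\big].\tag{8}$$

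The bracket could vanish for all $a\neq0$ only if $|k|^2$ divided $P(k)\bar P'(k)$. This is impossible, since $|k|^2$ is irreducible and divides no nonzero harmonic polynomial. Thus, for almost every direction of $a$, a rotation of $v$ about $\mathbf e$ makes $V(a)=-cR^{-M-N-1}$ with $c>0$.

For smooth $u$, choose $U:\mathbb R^3\to SO(3)$ with $U\mathbf e=u$, of the form $\mathsf R(\zeta)$ with $\zeta\to0$ near infinity. The product ansatz is $w=Uv_a$. Its charge is $Q(u)+Q(v)$, because the degrees of the $SU(2)$ lifts add.

**Theorem 1.** *Let $u,v$ be smooth solutions tending to $\mathbf e$. Suppose that their transverse parts equal their leading multipoles up to $O(r^{-M-2})$ and $O(r^{-N-2})$, and that these expansions can be differentiated twice. If $M\le N\le M+2$, then*

$$E(Uv_a)=E(u)+E(v)+V(a)+o(R^{-M-N-1}).$$

*Proof.* Divide space by the plane midway between the centres. Let $A$ be associated with $U$ as in (2).

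On the side of $u$, expand (2) in the transverse part of $v_a$, which is $O(\delta)$ with $\delta=|x-a|^{-N-1}$. The linear terms are a first variation at $u$, hence a divergence. The other terms of $\mathcal E(w)-\mathcal E(u)-\mathcal E(v_a)$ are $O(|A|^2\delta^2+|A|\delta^2/|x-a|)$, and they integrate to $O(R^{-2N-2})$.

On the side of $v$, use (3) both for $w$ and for $u=U\mathbf e$. Here $A=d(\mathbf e\times u)+\varrho$, with $\varrho=O(|x|^{-2M-3})$ and $\nabla\varrho=O(|x|^{-2M-4})$. Apart from $2J_v\cdot A$, the terms are bounded by

$$|\varrho|^2+|A|^2(|v_a-\mathbf e|^2+|\nabla v_a|^2)+|A|^4,$$

which integrates to $O(R^{-2M-4})$. The term $2J_v\cdot d(\mathbf e\times u)$ is a divergence.

The integral of $J_v\cdot\varrho$ is $O(R^{-2M-3}\log R)$, which suffices for $N\le M+1$. If $N=M+2$, then $|x-a||J_v|$ is integrable, and conservation makes the integral of $J_v$ over the half-space $O(R^{1-N})$. Subtracting $\varrho(a)$ then improves the bound to $O(R^{-2M-4})$.

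To leading order, the two divergences give the integral (8) over the plane. $\square$

For the axial solutions of charge 1 and 2, the lowest multipoles allowed by symmetry are a dipole and a quadrupole. Take the tails to be $p(x_1+ix_2)^M/r^{2M+1}$ and $qe^{i\alpha}(x_1+ix_2)^N/r^{2N+1}$, with $p,q>0$. Let $\Theta,\Phi$ be the polar angles of $a$, and put $k=N-M$.

On harmonic functions, $\partial_+\partial_-=-\partial_3^2$, where $\partial_\pm=\partial_1\pm i\partial_2$. So (8) becomes

$$V=(-1)^{k+1}\frac{8\pi pq\,2^MM!}{(2N-1)!!}\,\frac{P^k_{M+N}(\cos\Theta)\cos(\alpha+k\Phi)}{R^{M+N+1}},$$

where $P_l^k(\cos\Theta)=\sin^k\Theta\,P_l^{(k)}(\cos\Theta)$. In particular,

$$\begin{aligned}
V_{1+1}&=-8\pi pq\,(3\cos^2\Theta-1)\cos\alpha\;R^{-3},\\
V_{1+2}&=8\pi pq\,\sin\Theta\,(5\cos^2\Theta-1)\cos(\alpha+\Phi)\;R^{-4},\\
V_{2+2}&=-\tfrac{8\pi}3pq\,(35\cos^4\Theta-30\cos^2\Theta+3)\cos\alpha\;R^{-5}.
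\end{aligned}$$

The first formula is Ward's law [5]. Among the three, only $V_{1+2}$ depends on $\Phi$, as observed in [7].

### The far field of a minimizer

From now on we assume no regularity.

**Theorem 2.** *Every hopfion $u$ satisfies one of the following.*

1. *It equals $\mathbf e$ outside a ball.*
2. *It has a nonzero leading multipole $f$ of some order $M\ge1$, in the sense that*

$$\tau(R)=O(R^{-2M-1}),\qquad R^{-3}\int_{R<|x|<2R}|z-f|=O(R^{-M-3/2}).\tag{9}$$

*Proof.* Constants may depend on $u$.

*Step 1: an energy inequality.* Let $I(R)=\int_{R<|x|<2R}|z|$. We claim that for $R\ge R_0$ and $0<\delta,\theta\le1$,

$$\tau((1+\delta)R)\le\theta\,\tau(R)+C_\theta\,\delta^{-5}\big(R^{-5}I(R)^2+R^{-1}\tau(R)^2\big).\tag{10}$$

If $3\tau(R)/(\delta R)>\sigma_0/2$, the last term already dominates $\tau(R)$. Otherwise, put $X_j=\int_{R<|x|<2R}|u-\mathbf e|^j$. Choose $\rho\in(R,(1+\delta)R)$ on which $\sigma\le3\tau(R)/(\delta R)$ and $\ell^2\le3X_2/(\delta R)$. Lemma 2 applies, by (6).

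The extension cannot have energy less than $\tau(\rho)$, since by (1) it would then be a better field of the same charge. Taking $h$ to be a small multiple of $\theta\delta R$ gives

$$\tau(\rho)\le\tfrac\theta2\tau(R)+C_\theta\big((\delta R)^{-2}X_2+(\delta R)^{-3}\tau(R)^2\big).$$

Hölder's inequality and (6) give

$$X_2\lesssim X_1^{4/5}\tau(R)^{3/5},\qquad X_1\le I(R)+X_2/2\lesssim I(R)+R^2\tau(R).$$

Young's inequality now proves (10).

*Step 2: a weighted estimate.* By (4) and (6), $\int_{|y|>R}|G|/|y|\lesssim\tau(R)$ for $R\ge1$. Define

$$T(\beta)=\sup_{R\ge1}R^{2\beta-1}\tau(R),\qquad \mathcal G(\beta)=\int\max(1,|y|)^{\beta-2}|G|\,dy .$$

Then

$$\mathcal G(\beta)\lesssim1+\beta\int_1^\infty R^{\beta-2}\tau(R)\,dR.\tag{11}$$

So $T(b)<\infty$ implies $\mathcal G(\beta)<\infty$ for all $\beta<2b$.

By (4) and Liouville's theorem,

$$z(x)=\frac1{4\pi}\int\nabla_y|x-y|^{-1}\cdot G(y)\,dy .$$

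Let $f_l$ be the multipole obtained by replacing $|x-y|^{-1}$ with its Legendre term $|y|^lP_l(\hat x\cdot\hat y)|x|^{-l-1}$. It is defined when $\mathcal G(l+1)<\infty$, and $f_0=0$. For noninteger $\beta>0$ we claim that

$$\int_{|x|>1}|x|^{\beta-3}\Big|z-\sum_{l<\beta-1}f_l\Big|\,dx\le C_\beta\,\mathcal G(\beta),\tag{12}$$

with $C_\beta\lesssim\beta^2$ for $\beta\in\mathbb N+\frac12$. Subtracting terms from the kernel in this way is a device from unique continuation [21].

The $y$-gradient of the $l$-th Legendre term is at most $2l|y|^{l-1}|x|^{-l-1}$. Split the $x$-integral at $|x|=(1+1/\beta)|y|$.

- Inside, estimate the kernel and the subtracted terms separately. They contribute $\lesssim|y|^{\beta-2}\big(1+\sum_{l<\beta-1}l/(\beta-l-1)\big)$.
- Outside, sum the tail of the series. It contributes $\lesssim|y|^{\beta-2}\sum_{l>\beta-1}l(1+1/\beta)^{\beta-l-1}/(l+1-\beta)$.

Both sums are finite, and both are $O(\beta^2)$ for half-integers. When $|y|<1$ and $\beta<2$, the integral over $|x|>1$ is bounded directly. This proves (12).

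*Step 3: iteration.* Suppose that $T(b)<\infty$, that $\beta<2b$ is not an integer, and that $f_l=0$ for all $l<\beta-1$. Then (12) gives

$$I(R)\lesssim C_\beta\,\mathcal G(\beta)R^{3-\beta}.\tag{13}$$

Iterating (10), with $\delta=1$ and $\theta<2^{1-2\beta}$, gives $T(\beta)<\infty$.

Start from $T(1/2)<\infty$ and repeat this step. If we meet a first nonzero $f_M$, then $T(b)<\infty$ for all $b<M+1$. Estimate (12) with $\beta=M+3/2$ gives the second part of (9). It also gives $I(R)\lesssim R^{2-M}$, and (10) then yields the first part.

*Step 4: vanishing multipoles.* Otherwise every $f_l$ vanishes and every $T(\beta)$ is finite. For large half-integers $\beta$, use (10) with $\delta=1/\beta$ and $\theta=1/20$. Since $(1+\delta)^{2\beta}\theta<1/2$, the first term can be absorbed. With (11) and (13) we obtain

$$T(\beta)\le C^\beta+C\beta^{11}\,T\big(\tfrac{\beta+1}2\big)^2 .$$

Put $\beta_j=2^j+3/2$, so that $(\beta_j+1)/2\le\beta_{j-1}$. For a large constant $K$, the numbers $t_j=\log\max(T(\beta_j),K^{2^j})$ satisfy $t_j\le2t_{j-1}+Cj$. Hence $t_j\lesssim2^j$.

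Thus $\tau(R)\le R\,(R_1/R)^{2\beta_j}$ for some $R_1$ and all large $j$. It follows that $\tau(R)=0$ for $R>R_1$. $\square$

### Attraction of minimizers

**Theorem 3.** *Let $u,v$ be hopfions of charges $m,n$ whose leading multipoles have the same order $M$. Along any fixed direction of $a$ there are fields $w$ of charge $m+n$ with*

$$E(w)\le E_m+E_n+V(a)+o(R^{-2M-1}).$$

*In particular, $E_{m+n}<E_m+E_n$.*

*Proof.* Put $\varepsilon=R^{-M-1}$ and $\Lambda=R\varepsilon^2$. By (9) and (6), the functions $\varepsilon^{-1}(u(R\,\cdot)-\mathbf e)$ converge to $f_u$ away from the origin, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$.

We can therefore choose a ball $\Omega_1$ about $0$, of radius in $(R/16,R/8)$, on whose boundary $\mathsf R(f_u)^{-1}u$ has $\sigma=O(\varepsilon^2)$ and $\ell^2=o(R^2\varepsilon^2)$. Use Lemma 2, with $h/R\to0$ slowly enough. It extends this boundary map with energy $o(\Lambda)$, and the extension equals $\mathbf e$ beyond radius $R/2$.

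Do the same for $v_a$, with a ball $\Omega_2$ about $a$. Passing to subsequences, we may assume that both radii divided by $R$ converge. The two extensions form one field $w_0$ on $\Omega_0=\mathbb R^3\setminus(\Omega_1\cup\Omega_2)$.

Let $\chi$ be a cutoff equal to 1 for $|x|<R/4$ and to 0 for $|x|>R/2$. Define

$$w=\begin{cases}\mathsf R(f_v)\,u&\text{in }\Omega_1,\\ \mathsf R(f_u)\,v_a&\text{in }\Omega_2,\\ \mathsf R(\chi f_v)\,\mathsf R(f_u)\,\mathsf R((1-\chi)f_v)\,w_0&\text{in }\Omega_0.\end{cases}$$

The traces match. By (2), the field $B$ of $w$ differs from the sum of those of $u$ and $v_a$ by $o(1)$ in $L^{3/2}$. The mutual helicity of $u$ and $v_a$ tends to zero. So $Q(w)=m+n$ for large $R$, by (1).

Since $w_0$ has energy $o(\Lambda)$, formula (2) gives

$$E(w;\Omega_0)=\int_{\Omega_0}|\nabla(f_u+f_v)|^2+o(\Lambda).$$

In $\Omega_1$ use (3). There $|A|\lesssim\varepsilon/R$ and $A=d(\mathbf e\times f_v)+O(\varepsilon^2/R)$. Also $\int_{\Omega_1}|J|\lesssim R^{3/2}$ and $\int_{\Omega_1}|u-\mathbf e|=o(R^3)$. Hence

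$$E(w;\Omega_1)=E(u;\Omega_1)+\int_{\Omega_1}|\nabla f_v|^2+2\operatorname{Re}\int_{\Omega_1}(\nabla z-G)\cdot\nabla\bar f_v+o(\Lambda).$$

By (4), we may multiply $f_v$ in the last integral by a cutoff that vanishes for $|x|<R/32$ and equals 1 near $\partial\Omega_1$. The term with $G$ is then $O(R\varepsilon^3)$. By weak convergence, the remaining integral is $\int_{\partial\Omega_1}\bar f_v\partial_\nu f_u+o(\Lambda)$.

Lower semicontinuity also gives

$$E(u;\Omega_1)\le E_m-\int_{\mathbb R^3\setminus\Omega_1}|\nabla f_u|^2+o(\Lambda).$$

The same estimates hold in $\Omega_2$. Adding them, the squares cancel, and $E(w)-E_m-E_n$ is at most

$$2\operatorname{Re}\Big(\int_{\Omega_0}\nabla f_u\cdot\nabla\bar f_v+\int_{\partial\Omega_1}\bar f_v\partial_\nu f_u+\int_{\partial\Omega_2}\bar f_u\partial_\nu f_v\Big)+o(\Lambda).$$

Integration by parts identifies the main term with (8). We showed above that it can be made negative. $\square$

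**Theorem 4.** *The minimal energy is attained at charge $\pm2$.*

*Proof.* We first show that

$$E_m>E_1\quad\text{for }|m|\ge3.\tag{14}$$

The Hopf map composed with inverse stereographic projection has quadratic energy $32\pi^2$ and quartic energy $16\pi^2$. Rescaling it gives $E_1\le32\pi^2\sqrt2$, as in [13].

For a lower bound, let $b_\pm(k)$ be the helical components of the Fourier transform of $B$. Then

$$H=(2\pi)^{-3}\int\frac{|b_+|^2-|b_-|^2}{|k|}\,dk,\qquad |b_\pm(k)|\le\frac1{\sqrt2}\int|B\times\hat k|\,dx .$$

By Cauchy–Schwarz, the angular mean of $|b_\pm|^2$ is at most $\|B\|_1^2/3$. Using $|k|^{-1}\le K^{-1}+(|k|^{-1}-K^{-1})_+$, we get

$$|H|\le\frac{\|B\|_2^2}K+\frac{K^2\|B\|_1^2}{36\pi^2}.$$

Optimizing in $K$ gives $|H|^3\le\frac3{16\pi^2}\|B\|_1^2\|B\|_2^4$. Since $E\ge2\|B\|_1^{1/2}\|B\|_2$, we obtain $E_m\ge32\pi^2\,3^{-1/4}|m|^{3/4}$. For $|m|\ge3$ this is at least $32\pi^2\sqrt3$, which proves (14).

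Suppose now that $2\notin\mathcal S$, and take a splitting of 2. It has at least two terms, none equal to $\pm2$. Their total energy is at most $E_2\le2E_1$. By (14), the splitting is $1+1$, and $E_2=2E_1$.

Let $u$ be a hopfion of charge 1. If it has a leading multipole, Theorem 3 gives $E_2<2E_1$, a contradiction. Otherwise it is constant outside a ball, by Theorem 2. Two disjoint copies then attain $E_2$, again a contradiction. $\square$

### Absorption by a large hopfion

**Theorem 5.** *For all integers $m\ne0$ and $n$,*

$$E_{m+n}\le E_m+C\big(|n|^{1/2}+|n|\,|m|^{-1/4}\big).\tag{15}$$

*Hence, for $n\neq0$, the binding energy satisfies*

$$E_m+E_n-E_{m+n}\ge\big(1-C|n|^{-1/4}-C|n/m|^{1/4}\big)E_n .$$

The proof uses the relation between helicity and linked flux [22]. A ring of radius $\rho$ costs energy of order $\rho$, but links flux of order $\rho^2$.

*Proof.* By (7) and (F2), we may assume that $|m|$ is large and $|n|\le|m|/2$. Put $L=|m|^{1/4}$, and take $u$ of charge $m$ with $E(u)\le E_m+1\lesssim L^3$.

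*Step 1: a region with mean flux.* We have

$$H(B)=\int_0^\infty\langle B,\operatorname{curl}e^{t\Delta}B\rangle\,dt .$$

The integrand is bounded by a constant times each of

$$t^{-1/2}L^3,\qquad t^{-2}L^6,\qquad t^{-1/2}L^3\|e^{t\Delta/2}B\|_\infty .$$

Since $|H|=16\pi^2L^4$, the first two bounds show that at least half of it comes from times $t\asymp L^2$. The third then gives $\|e^{t\Delta/2}B\|_\infty\ge c$ for some such $t$.

After a rotation of space, there is therefore a Gaussian probability density $\gamma\lesssim L^{-3}$, of width comparable to $L$, with $\int\gamma B_3\ge c$. The function $x\mapsto\int\gamma(y)B_3(y+x)\,dy$ has gradient $O(1/L)$. So it is at least $c/2$ for $|x|\le c'L$.

Let $2\le\rho\le c'L$, and choose $y$ at random with density $\gamma$. Let $\Phi(y)$ be the flux of $B$ through the horizontal disc with centre $y$ and radius $\rho$. Its mean is $\gtrsim\rho^2$. Its mean square is $\lesssim\rho^4L^{-3}\|B\|_2^2\lesssim\rho^4$.

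*Step 2: opening a tube.* We use the opening construction of Brezis and Li [23]. Let $\mathcal T$ be the tube of unit radius around the horizontal circle of radius $\rho$ about the origin. Give it coordinates $(s,\xi)$, where $s$ is arclength and $|\xi|<1$.

Define $\phi(s,\xi)=(s,\lambda(|\xi|)\xi)$, where $\lambda$ is a cutoff equal to 0 on $[0,1/2]$ and to 1 near 1. Extend $\phi$ by the identity, and put $u_y(x)=u(y+\phi(x))$.

The Coulomb potential $W$, viewed as a 1-form, lies in $W^{1,2}$. Mollification and Fubini's theorem show that, for almost every $y$, the chain rule holds for $u_y$, and $W_y=\phi^*W(y+\cdot)$ is an $L^2$ potential for $u_y^*\omega$. Since $\phi$ has degree one, $\int W_y\wedge dW_y=\int W\wedge dW$. Thus $Q(u_y)=m$.

The mean of $E(u_y;\mathcal T)$ is $\lesssim|\mathcal T|L^{-3}E(u)\lesssim\rho$. By the Paley–Zygmund and Markov inequalities, we can fix $y$ such that

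$$\Phi(y)\asymp\rho^2,\qquad E(u_y;\mathcal T)\lesssim\rho .$$

*Step 3: inserting a ring.* In the inner tube $|\xi|<1/2$, the field $u_y$ is a function $k(s)$, with $\int|k'|^2\lesssim\rho$. There $W_y$ is a function of $s$ times $ds$, with circulation $\Phi(y)$.

Parallel transport along $k$, corrected by a uniform rotation about $\mathbf e$, gives a closed loop $O(s)\in SO(3)$ with $O(s)\mathbf e=k(s)$ and $|O'|\lesssim1+|k'|$. Fix a smooth map $g$ from the disc $|\xi|\le1/2$ to $S^2$, of degree $\pm1$ and equal to $\mathbf e$ near the boundary.

Replace $u_y$ by $O(s)g(\xi)$ in the inner tube, and call the result $w$. Each minor contains at most one $s$-derivative, so the ring has energy $\lesssim\rho$.

The added field $B'$ is supported in the inner tube and has flux $\pm4\pi$ through every cross-section. Therefore

$$16\pi^2\big(Q(w)-m\big)=\pm8\pi\Phi(y)+H(B'),\qquad |H(B')|\lesssim\rho^{4/3}.$$

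We conclude that for $\rho_0\le\rho\le c'L$, and for either sign, there is an integer $j$ with

$$c_1\rho^2\le j\le C_1\rho^2,\qquad E_{m\pm j}\le E_m+C\rho .\tag{16}$$

*Step 4: reaching the exact charge.* If the remaining distance to $m+n$ is $d$, apply (16) with $\rho=\min(c'L/2,\sqrt{d/C_1})$. This never overshoots, and all intermediate charges are comparable to $m$.

The steps with $\rho=c'L/2$ cost $\lesssim|n|/L$ in total. In the other steps $d$ decreases geometrically, so they cost $\lesssim|n|^{1/2}$. Once $\rho<\rho_0$, the distance $d$ is bounded, and (7) completes the proof. $\square$

**Theorem 6.** *There is $c>0$ such that, for every $X\ge1$, at least $cX$ of the charges $1\le m\le X$ have a hopfion. Moreover, every splitting has at most $K$ terms, where $K$ does not depend on the charge.*

*Proof.* Divide a splitting of $Q$ into two groups, of total charges $m$ and $n$. Suppose that $|n|\le\eta|m|$. By (F2), (7) and (15),

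$$c|n|^{3/4}\le\sum_{\text{second group}}E_{m_j}\le E_Q-E_m\le C\big(|n|^{1/2}+\eta^{1/4}|n|^{3/4}\big).\tag{17}$$

Fix $\eta$ small. Then $|n|\le n_0$ for a universal $n_0$, and the second group has a bounded number of terms.

Order the terms by decreasing $|m_j|$. From $\sum|m_j|^{3/4}\lesssim|Q|^{3/4}$ we get $|m_j|\lesssim|Q|j^{-4/3}$. So the terms beyond a fixed index form a group to which (17) applies. This proves the second claim.

For the first claim, let $X$ be a large integer and put $\psi(t)=\min\big((t/X)^{7/8},(t/X)^{1/2}\big)$. Let $m_*\ge1$ minimize $E_m/\psi(m)$, and call the minimum $\mu$. By (F2), the minimum exists and $m_*\asymp X$.

For $m_*\le Q\le(1+\delta)m_*$, inequality (7) and (F2) give

$$E_Q\le(1+C\delta^{3/4})E_{m_*}\le(1+C\delta^{3/4})\,\mu\,\psi(Q).$$

Take a splitting of $Q$, and put $S=\sum|m_j|\ge Q$. Since $\psi(t)t^{-7/8}$ is nonincreasing,

$$E_Q\ge\mu\sum\psi(|m_j|)\ge\mu\,\psi(S)\sum\big(|m_j|/S\big)^{7/8}\ge\mu\,\psi(Q)\big(S/|m_1|\big)^{1/8}.$$

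For a small fixed $\delta$, these two inequalities force $|Q-m_1|\le S-|m_1|\le\eta|m_1|$. By (17), $|Q-m_1|\le n_0$.

Every integer in $[m_*,(1+\delta)m_*]$ thus lies within $n_0$ of $\mathcal S$. This gives at least $cX$ attained charges in $[1,CX]$. Rescaling $X$ proves the claim for large $X$, and $1\in\mathcal S$ covers bounded $X$. $\square$

## Conclusion

We have obtained analytical long-distance laws for the systems studied numerically in [7]. For true minimizers, we proved attraction between hopfions with leading multipoles of equal order, and strong binding whenever $1\ll|n|\ll|m|$. As a result, a hopfion of charge 2 exists, and hopfions exist for a set of charges of positive lower density.

Theorem 1 assumes smooth solutions with the stated asymptotics, whereas Theorems 2–6 rest only on (F1)–(F3) and standard analysis. We have not proved existence at every charge, nor that the charge 2 minimizer is the axial solution found numerically. The long-distance method leaves open the case of multipoles of very different orders, and the possibility of a compactly supported minimizer.
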